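\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\epsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\wt}{\widetilde}

\title[The generic error term in higher rank lattice counting]{The exact almost-everywhere exponent in the higher rank hyperbolic lattice counting problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponent of the error term in the hyperbolic lattice counting problem for $\SL(n,\Z)$ at almost every pair of base points. Chatzakos, Dimakis and Katsivelos obtained the exponent $n(n-1)-\min\{n/2,2\}$. For $n\ge4$ we show that the true exponent is $n(n-2)+\Theta$, where $\Theta\le1$ is the supremum of the real parts of the zeros of the Riemann zeta function, and that the error is $\Omega(T^{n(n-2)+1/2})$ at every pair. For $n=3$ the true exponent also involves the cuspidal spectrum, and is at most $57/14$. For $n\ge15$ we also treat almost every point of the diagonal.
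\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and general setting}
Let $n\ge3$, $G=\SL(n,\R)$, $K=\mathrm{SO}(n)$, $\Gamma=\SL(n,\Z)$ and $X=\Gamma\backslash G/K$. Write $d=n(n-1)$, and let $\|g\|=\sqrt{\tr(gg^T)}$ be the Frobenius norm. The higher rank analogue of the hyperbolic circle problem concerns
\[
N_n(T;z,w)=\#\{\gamma\in\Gamma:\|z^{-1}\gamma w\|\le T\},\qquad z,w\in G,
\]
and the error term
\[
E_n(T;z,w)=N_n(T;z,w)-c_nT^d,\qquad
c_n=\frac{\pi^{n^2/2}}{\Gamma(\frac d2+1)\Gamma(\frac n2)\zeta(2)\cdots\zeta(n)}.
\]
Duke, Rudnick and Sarnak \cite{DRS} proved $E_n\ll T^{d-\delta_n+\e}$ for every pair $z,w$ with $\delta_n=1/(n+1)$, and this saving was roughly doubled in \cite{GNY}. Blomer and Lutsko \cite{BL} reached $\delta_3=1$, $\delta_4=6/5$ and $\delta_n=1+1/\sqrt2+O(1/n)$. On average over the diagonal $z=w$ they obtained the saving $2+O(1/n)$.

In rank one, Chatzakos and Dimakis \cite{CD} used maximal estimates to prove square-root cancellation for almost all pairs; see also \cite{Vo}. In higher rank their method gave the following.

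\begin{theorem}[Chatzakos--Dimakis--Katsivelos \cite{CDK}]\label{cdk}
Let $n\ge3$ and $w\in G$. For almost every $z\in G$ and every $\e>0$,
\[
E_n(T;z,w)\ll T^{d-\min\{n/2,2\}+\e}.
\]
\end{theorem}

They also showed that $E_n(T;I,I)=\Omega(T^{d-2})$, so no saving above $2$ holds for all pairs. This leaves open the size of the error at a typical pair.

\subsection{Our results}
Let $\Theta$ be the supremum of $\Re\varrho$ over the nontrivial zeros $\varrho$ of $\zeta$. Let $\vartheta$ be the supremum of $\|\Re\mu\|_\infty$ over the spectral parameters $\mu$ of Maass cusp forms for $\SL(3,\Z)$. Then $1/2\le\Theta\le1$, and $0\le\vartheta\le5/14$ by \cite{KS,BB}. Put
\[
\Theta_3=\max\{\Theta,3\vartheta\},\qquad \Theta_n=\Theta\quad(n\ge4).
\]
Our main result is the following.

\begin{theorem}\label{main}
Let $n\ge3$ and $w\in G$. There is a set $B_w\subset G$ of full measure such that, for all $z\in B_w$ and $\e>0$,
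\[
E_n(T;z,w)=O_{n,z,w,\e}\big(T^{d-n+\Theta_n+\e}\big)\qquad(T\ge1).
\]
The same holds with $z$ fixed and $w$ varying. In particular, for $z\in B_w$,
\[
E_3(T;z,w)\ll T^{57/14+\e},\qquad E_n(T;z,w)\ll T^{d-(n-1)+\e}\quad(n\ge4).
\]
\end{theorem}

Thus the exponents $9/2$ and $10$ of Theorem \ref{cdk} for $n=3,4$ drop unconditionally to $4.071\ldots$ and $9$. For all $n\ge4$ the saving $2$ is replaced by $n-1$. Theorem \ref{main} is optimal in every rank.

\begin{theorem}\label{omega}
\begin{enumerate}
\item[(a)] For $n\ge4$ and every pair $z,w$ we have $E_n(T;z,w)=\Omega(T^{d-n+1/2})$.
\item[(b)] For $n\ge3$, almost every pair $z,w$ and every $\e>0$ we have $E_n(T;z,w)=\Omega(T^{d-n+\Theta_n-\e})$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{exact}
For $n\ge3$ and almost every pair $z,w$,
\begin{equation}\label{limsup}
\limsup_{T\to\infty}\frac{\log|E_n(T;z,w)|}{\log T}=d-n+\Theta_n.
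\end{equation}
For each $n\ge4$, the Riemann hypothesis is equivalent to the bound $E_n\ll T^{d-n+1/2+\e}$ for almost all pairs and all $\e>0$.
\end{corollary}

\begin{remark}
The preprint \cite{OAI} states that $\Theta\le7/8$. A proof that $\Theta=1/2$ was announced by Alp\"oge in November 2026; see the account in \cite[\S6.2]{Guo}. We use neither result. Granting the latter, for $n\ge4$, every $w$ and almost every $z$, the exponent is exactly $d-n+1/2$, and no pair has a smaller one.
\end{remark}

The zeros enter through an explicit formula. Let $Z(g,\nu)=\sum_{v\in\Z^n\setminus\{0\}}|vg|^{-\nu}$ be the Epstein zeta function, where $v$ is a row vector. With a constant $\kappa_n>0$ fixed in Proposition \ref{smooth}, put
\begin{equation}\label{Phi}
\Phi(S)=\Phi(S;z,w)=\kappa_n\,\frac{\Gamma(\frac{\xi-1}2)}{\Gamma(\frac S2)}\,\frac{Z(z,n-\xi)Z(w,\xi)}{\zeta(n-\xi)\zeta(\xi)},\qquad \xi=S-d+n.
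\end{equation}

\begin{theorem}\label{explicit}
Let $n\ge4$ and $w\in G$. For almost every $z$ and every $\e>0$,
\begin{equation}\label{formula}
N_n(T;z,w)=c_nT^d+\frac1{2\pi i}\int_{(d-n/2)}\Phi(S)\,T^S\,\frac{dS}S+O(T^{d-n+\e}).
\end{equation}
For $n=3$ the same holds with error $O(T^{3+3\vartheta+\e})$.
\end{theorem}

The methods of \cite{CD,CDK} give no information on the diagonal, as their authors point out. In large rank we can treat it, together with every submanifold whose dimension is a large enough multiple of $n$.

\begin{theorem}\label{manifold}
Let $\mathcal M$ be a smooth submanifold of $G/K\times G/K$. Suppose that $\dim\mathcal M\ge30n$, or that $\mathcal M$ is the diagonal and $n\ge15$. Then \eqref{formula} and the bound of Theorem \ref{main} hold for almost every $(z,w)\in\mathcal M$. In the second case \eqref{limsup} also holds almost everywhere on $\mathcal M$.
\end{theorem}

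\begin{remark}
The dimension must grow linearly with $n$. Take $w=I$, and let $z$ run over the $m$-dimensional family of positive diagonal matrices in $G$ whose last $n-m$ entries are equal. Then $\|z^{-1}\gamma\|^2$ is a fixed linear form in $m+1$ sums of integer squares, so it takes $O(T^{2m+2})$ values up to $T^2$. The jumps of $N_n$ force $E_n=\Omega(T^{d-2m-2})$. Hence the conclusion fails on the whole family when $m<(n-3)/2$.
\end{remark}

\begin{remark}
We do not produce an explicit point of $B_w$ or one set valid for all $w$, and we do not treat the diagonal for $n\le14$. By \eqref{limsup}, lowering $57/14$ for $n=3$ is equivalent to lowering the bound $\vartheta\le5/14$.
\end{remark}

\subsection{Strategy of proof}
The two entries of $\min\{n/2,2\}$ in Theorem \ref{cdk} have different causes.

The value $2$ comes from the range $\|\mu\|\le T^{2-\kappa}$ in which the spherical transform of a ball is estimated in \cite{BL,CDK}. We work instead with $\|g\|^{-S}$, whose transform is a quotient of gamma functions, as in \cite{DRS,BL}. This amounts to expanding a height zeta function spectrally; compare \cite{STT}. We prove a Lindel\"of bound for this expansion in mean square over $z$, at all frequencies. The use of orthogonality in $z$, and of cancellation against the spectral density, is taken from \cite{CD,CDK}. Tonelli's theorem then replaces the maximal estimate.

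The value $n/2$ comes from the degenerate Eisenstein series, which produce the integral in \eqref{formula}. This integral has $L^2(X)$-norm of order $T^{d-n/2}$, so a mean square argument cannot do better. For fixed $z$, however, its contour can be moved up to the zeros of $\zeta$. A similar mechanism is classical for closed horocycles \cite{Za}, and zero-free regions play a related role in the cusp problem of \cite{Vo}.

For Theorem \ref{manifold} we treat low frequencies spectrally, and high frequencies by almost orthogonality of the terms indexed by $\Gamma$.

\section{Background material}

\subsection{Notation}
Implied constants may depend on $n,z,w,\e$ and on fixed test functions. The complex variables $S$ and $s$ are always related by
\[
S=\frac d2+ns,\qquad s=\sigma+it,\qquad\text{and we put}\quad Y=1+|t|.
\]

\subsection{The pre-trace formula}
Let $G=NAK$ be the Iwasawa decomposition, and let $\rho_j=\frac{n+1}2-j$. A joint eigenfunction of the invariant differential operators on $G/K$ has \emph{parameter} $\mu\in\C^n$, where $\sum\mu_j=0$, if it has the same eigenvalues as $\mathsf nak\mapsto a^{\rho-\mu}$. The parameter is defined up to permutation. The spherical transform of a bi-$K$-invariant function $f$ is
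\[
h_f(\mu)=\int_A\int_Nf(a\mathsf n)\,a^{\rho-\mu}\,d\mathsf n\,da.
\]
Let $(\Pi,d\omega)$ be the spectrum of $L^2(X)$, both discrete and continuous, with eigenfunctions $u_\omega$ and parameters $\mu_\omega$. For smooth $f$ of compact support,
\begin{equation}\label{pretrace}
\sum_{\gamma\in\Gamma}f(z^{-1}\gamma w)=\int_\Pi h_f(\mu_\omega)u_\omega(z)\overline{u_\omega(w)}\,d\omega.
\end{equation}
We also have Bessel's inequality
\begin{equation}\label{bessel}
\Big\|\int_\Pi c(\omega)u_\omega\,d\omega\Big\|_{L^2(X)}^2\ll\int_\Pi|c(\omega)|^2\,d\omega.
\end{equation}
See \cite{MW2} and \cite[\S2]{BL}. We write $\mu=m+i\tau$ with $m,\tau\in\R^n$, and $\beta(\mu)=\|m\|_\infty$. On $\Pi$ we have $\beta\le(n-1)/2$, and unitarity gives the equality of multisets
\begin{equation}\label{unitary}
\{\mu_j\}=\{-\overline{\mu_j}\}.
\end{equation}

\subsection{The Epstein zeta function}
The function $Z(g,\nu)$ is real analytic in $g$ and meromorphic in $\nu$, with a single pole at $\nu=n$. With $g^*=(g^T)^{-1}$ it satisfies \cite{Te}
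\begin{equation}\label{fe}
\pi^{-\nu/2}\Gamma(\tfrac\nu2)Z(g,\nu)=\pi^{-(n-\nu)/2}\Gamma(\tfrac{n-\nu}2)Z(g^*,n-\nu).
\end{equation}
The Phragm\'en--Lindel\"of principle gives
\begin{equation}\label{convex}
Z(g,\nu)\ll|\nu|^{(n-\Re\nu)/2+\e}\qquad(0\le\Re\nu\le n,\ |\Im\nu|\ge1).
\end{equation}
The Eisenstein series attached to the partition $(n-1,1)$ and the constant function is $Z(g,\nu)/2\zeta(\nu)$. It is a sum of translates of $\mathsf nak\mapsto a_n^{-\nu}$, so its parameter $\mu(\nu)$ is
\begin{equation}\label{munu}
\mu_j(\nu)=\frac{n+1}2-j-\frac\nu n\quad(j<n),\qquad\mu_n(\nu)=(n-1)\Big(\frac\nu n-\frac12\Big).
\end{equation}
The series with $\Re\nu=n/2$ form the \emph{Epstein family} in $\Pi$. Its contribution to \eqref{pretrace} is a positive constant, depending only on $n$, times
\begin{equation}\label{epstein}
\frac1{2\pi i}\int_{(n/2)}h_f(\mu(\nu))\frac{Z(z,\nu)Z(w,n-\nu)}{\zeta(\nu)\zeta(n-\nu)}\,d\nu.
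\end{equation}

\section{Bounds on the spectral parameters}

Let $\Pi^*$ be $\Pi$ with the constant function and the Epstein family removed. Put
\[
b=\frac{n-3}2\quad(n\ge4),\qquad b=\vartheta\quad(n=3).
\]
Then $b<(n-2)/2$, and $d/2+nb$ equals $d-n$ for $n\ge4$ and $3+3\vartheta$ for $n=3$. Let $\Pi_\ell$ be the set of $\omega\in\Pi$ for which at least $\ell$ coordinates of $\tau_\omega$ coincide.

\begin{proposition}\label{gap}
For $\omega\in\Pi^*$ we have $\beta(\mu_\omega)\le b$. If $n=3$, then $\beta(\mu_\omega)=0$ on $\Pi^*$ unless $u_\omega$ is a cusp form. If $\ell\ge1$ is an integer and $\beta(\mu_\omega)>(\ell-1)/2$, then $\omega\in\Pi_\ell$.
\end{proposition}

\begin{proof}
By the M{\oe}glin--Waldspurger classification (\cite{MW1}; see \cite[\S2]{BL}), $\mu_\omega$ is a union of blocks of types $(f,k)$, whose sizes $fk$ add up to $n$. Such a block consists of the numbers
\[
\lambda_a+iy+\frac{k+1}2-j\qquad(1\le a\le f,\ 1\le j\le k),
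\]
where $y\in\R$ and $\lambda$ is the parameter of a cusp form of level one on $\mathrm{GL}(f)$. We have $\|\Re\lambda\|_\infty\le1/2$ by the Jacquet--Shalika bound. For $f\le2$ we have $\Re\lambda=0$, since $\SL(2,\Z)$ has no exceptional eigenvalues \cite[Ch.~11]{Iw}. So the real parts in a block are at most $(k-1)/2$ in absolute value if $f\le2$, and at most $k/2$ in general. As the block has $k$ entries with the same imaginary part, the last assertion follows.

The type $(1,n)$ gives the constant function, and $(1,n-1)$ gives the Epstein family. Every other type with $f\le2$ has $k\le n-2$. If $f\ge3$ and $n\ge4$, then $k\le n-3$. If $f=n=3$, then $u_\omega$ is a cusp form. This proves the first two assertions.
\end{proof}

Put $\mathcal W(\tau)=\prod_{i<j}(1+|\tau_i-\tau_j|)$, a product of $d/2$ factors.

\begin{proposition}[{\cite[Lemma 1]{BL}}]\label{local}
For $w\in G$ and $\tau\in\R^n$ with $\sum\tau_j=0$,
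\[
\int_{\|\tau_\omega-\tau\|\le1}|u_\omega(w)|^2\,d\omega\ll_w\mathcal W(\tau).
\]
\end{proposition}

\section{The spherical transform of a power of the norm}

The next formula is the computation of \cite{DRS} and \cite[Lemma 3]{BL}, in the form we need.

\begin{lemma}\label{transform}
There is $C_n>0$ such that, for $\Re S>d$ and $\mu=\mu_\omega$, the spherical transform of $\|g\|^{-S}$ converges absolutely and equals
\[
H(S,\mu):=\frac{C_n}{\Gamma(S/2)}\prod_{j=1}^n\Gamma\Big(\frac{s-\mu_j}2\Big).
\]
\end{lemma}

\begin{proof}
We have $\|a\mathsf n\|^2=\|a\|^2+\sum_{i<j}a_i^2\mathsf n_{ij}^2$ and $a^\rho=\prod a_i^{n-i}$. Hence, up to the normalization of Haar measure,
\[
a^\rho\int_Ne^{-\pi y\|a\mathsf n\|^2}\,d\mathsf n=y^{-d/4}e^{-\pi y\|a\|^2}.
\]
Integrate against $y^{S/2}a^{-\mu}\,da\,dy/y$ and substitute $x_j=y^{1/2}a_j$. The left side gives $\pi^{-S/2}\Gamma(S/2)$ times the transform. The right side gives a constant multiple of
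\[
\prod_j\int_0^\infty x^{s-\mu_j}e^{-\pi x^2}\frac{dx}x=2^{-n}\pi^{-ns/2}\prod_j\Gamma\Big(\frac{s-\mu_j}2\Big).
\]
All integrals converge absolutely, because $\sigma>(n-1)/2\ge\beta(\mu)$.
\end{proof}

The poles of $H$ lie among the points $s=\mu_j-2k$ with $k\ge0$. The following bound has no restriction on the size of $\mu$.

\begin{lemma}\label{stirling}
Let $\mu=\mu_\omega$. Suppose that $\sigma$ lies in a fixed compact subset of $(0,\infty)$, and that $s$ has distance $\gg1$ from all the points $\mu_j-2k$. Then for every $B>0$,
\[
H(S,\mu)\ll_BY^{\frac12-\frac d4}\Big(1+\frac{\|\tau\|}Y\Big)^{-B}\prod_{j=1}^n(1+|t-\tau_j|)^{-1/2}.
\]
\end{lemma}

\begin{proof}
Put $\mathcal E=\sum_j|t-\tau_j|-n|t|$. This is nonnegative, since $\sum\tau_j=0$. Stirling's formula gives
\[
H(S,\mu)\ll Y^{\frac12-\frac d4-\frac{n\sigma}2}e^{-\pi\mathcal E/4}\prod_j(1+|t-\tau_j|)^{(\sigma-m_j-1)/2}.
\]
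By \eqref{unitary}, the $m_j$ sum to zero over each set of indices with a common value of $\tau_j$. They therefore cancel from the product. Since $|t-\tau_j|\le n|t|+\mathcal E$, we have
\[
\prod_j(1+|t-\tau_j|)^{\sigma/2}\ll\big(Y(1+\mathcal E)\big)^{n\sigma/2},\qquad1+\frac{\|\tau\|}Y\ll1+\mathcal E.
\]
The exponential absorbs every power of $1+\mathcal E$.
\end{proof}

\section{Root products and spectral estimates}

The first bound below uses the cancellation found in \cite[\S5]{CDK}. The second uses the observation of \cite{BL} that very non-tempered parameters lie on many walls.

\begin{lemma}\label{roots}
For $V\ge Y$ and $1\le\ell<n$,
\begin{align}
\int_{\|\tau_\omega\|\le V}\prod_j(1+|t-\tau_{\omega,j}|)^{-1}|u_\omega(w)|^2\,d\omega&\ll V^{\frac d2-1}\log2V,\label{r1}\\
\int_{\substack{\omega\in\Pi_\ell\\\|\tau_\omega\|\le V}}\prod_j(1+|t-\tau_{\omega,j}|)^{-1/2}|u_\omega(w)|^2\,d\omega&\ll V^{\frac d2+\frac{n-\ell^2}2}.\label{r2}
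\end{align}
\end{lemma}

\begin{proof}
The products and $\mathcal W$ vary by bounded factors on unit balls. By Proposition \ref{local} we may therefore replace $|u_\omega(w)|^2d\omega$ by $\mathcal W(\tau)d\tau$ on $\|\tau\|\ll V$. Here $d\tau$ is Lebesgue measure on the hyperplane $\sum\tau_j=0$ in \eqref{r1}. In \eqref{r2} it is Lebesgue measure on the finitely many subspaces of this hyperplane where $\ell$ given coordinates coincide.

For \eqref{r1}, choose $k$ with $|t-\tau_k|$ minimal. Then $1+|\tau_j-\tau_k|\le2(1+|t-\tau_j|)$ for all $j$. So $n-1$ factors of $\mathcal W$ cancel, and the integrand is $\ll V^{d/2-(n-1)}(1+|t-\tau_k|)^{-1}$. The integral of the last factor is $\ll V^{n-2}\log2V$.

For \eqref{r2}, suppose that $\tau_1=\dots=\tau_\ell$. Then $\mathcal W\ll V^{d/2-\ell(\ell-1)/2}$. Drop the first $\ell$ factors of the product. Each of the free coordinates $\tau_{\ell+1},\dots,\tau_n$ contributes $O(V^{1/2})$.
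\end{proof}

Let $\Pi'\subset\Pi_\ell$, and suppose that $s$ satisfies the hypotheses of Lemma \ref{stirling} uniformly on $\Pi'$. We use $2|u_\omega(z)u_\omega(w)|\le|u_\omega(z)|^2+|u_\omega(w)|^2$ and sum \eqref{r2} over $V=2^kY$, $k\ge0$. This gives
\begin{equation}\label{pointwise}
\int_{\Pi'}|H(S,\mu_\omega)u_\omega(z)u_\omega(w)|\,d\omega\ll Y^{e_\ell},\qquad e_\ell=\frac{n^2+n+2}4-\frac{\ell^2}2.
\end{equation}

Now fix $\sigma$ with
\begin{equation}\label{line}
b<\sigma<\frac{n-2}2.
\end{equation}
By Proposition \ref{gap} and \eqref{munu}, the only points $\mu_j-2k$ with real part greater than $b$ are
\begin{equation}\label{twopoles}
\rho_1=\frac{n-1}2\qquad\text{and}\qquad\mu_1(\nu)=\frac{n-1}2-\frac\nu n\quad(\Re\nu=n/2).
\end{equation}
They come from the constant function and the Epstein family, and both have real part at least $(n-2)/2$. So Lemma \ref{stirling} applies on all of $\Pi$. By \eqref{pointwise} with $\ell=1$, the integral
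\[
R(S;z,w)=\int_\Pi H(S,\mu_\omega)u_\omega(z)\overline{u_\omega(w)}\,d\omega
\]
converges absolutely and grows at most polynomially in $t$.

\begin{proposition}[Lindel\"of bound in mean square]\label{lindelof}
For fixed $\sigma$ as in \eqref{line} and all $t\in\R$,
\[
\int_X|R(S;z,w)|^2\,dz\ll_w\log2Y.
\]
The same holds with the roles of $z$ and $w$ exchanged.
\end{proposition}

\begin{proof}
By \eqref{bessel}, Lemma \ref{stirling} and \eqref{r1}, the integral is
\[
\ll\int_\Pi|H(S,\mu_\omega)u_\omega(w)|^2\,d\omega\ll Y^{1-\frac d2}\sum_{k\ge0}2^{-kd}(2^kY)^{\frac d2-1}\log(2^{k+1}Y)\ll\log2Y.
\]
For the second assertion, apply the same argument to $\overline R$.
\end{proof}

\section{The almost-everywhere estimate and unsmoothing}

\subsection{The smoothed explicit formula}
We begin with the analytic properties of \eqref{Phi}.

\begin{lemma}\label{Philemma}
In the strip $0<\Re\xi\le n/2$, the function $\Phi$ has poles only at nontrivial zeros of $\zeta(\xi)$. For $\Theta+\e\le\Re\xi\le n/2$ and small $\e>0$,
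\[
\Phi(S)\ll|S|^{-(n^2-3n+1)/2+\e}\ll|S|^{-1/3}.
\]
\end{lemma}

\begin{proof}
In this strip the Epstein zeta functions are holomorphic and $1/\zeta(n-\xi)$ is bounded. The pole of $\Gamma(\frac{\xi-1}2)$ at $\xi=1$ is cancelled by the zero of $1/\zeta(\xi)$. The gamma quotient is $\ll|S|^{-(n-1)^2/2}$, and $Z(z,n-\xi)Z(w,\xi)\ll|S|^{n/2+\e}$ by \eqref{convex}. Finally, $1/\zeta(\xi)\ll|S|^\e$ for $\Re\xi\ge\Theta+\e$, by Littlewood's argument \cite[\S14.2]{Ti}.
\end{proof}

Call a function $W$ on $[0,\infty)$ \emph{admissible} if it is smooth, compactly supported and constant near $0$. Its Mellin transform $\wt W(S)=\int_0^\infty W(x)x^{S-1}dx$ is holomorphic for $\Re S>0$ and decays rapidly in vertical strips. Put
\[
\Delta(W)=\sum_{\gamma\in\Gamma}W(\|z^{-1}\gamma w\|)-dc_n\wt W(d)-\frac1{2\pi i}\int_{(d-n/2)}\wt W(S)\Phi(S)\,dS.
\]

\begin{proposition}\label{smooth}
There is $\kappa_n>0$ such that, for all $z,w$, all admissible $W$ and all $\sigma$ as in \eqref{line},
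\[
\Delta(W)=\frac1{2\pi i}\int_{(d/2+n\sigma)}\wt W(S)R(S;z,w)\,dS.
\]
\end{proposition}

\begin{proof}
Let $f(g)=W(\|g\|)$. Mellin inversion and Lemma \ref{transform} give
\[
h_f(\mu_\omega)=\frac1{2\pi i}\int_{(d+1)}\wt W(S)H(S,\mu_\omega)\,dS.
\]
For each $\omega$, move the line to $\Re s=\sigma$, and insert the result in \eqref{pretrace}. By \eqref{pointwise} and Fubini's theorem, the shifted integrals give the stated right side. The only poles crossed are those in \eqref{twopoles}, which lie at $S=d$ and $S=d-\nu$.

For the constant function, $H(S,\rho)=\int_G\|g\|^{-S}dg$. The volume of $\{\|g\|\le T\}$ is asymptotic to $c_n\vol(\Gamma\backslash G)T^d$ \cite{DRS}. So the pole at $S=d$ contributes $dc_n\wt W(d)$.

For the Epstein family, \eqref{munu} gives $\mu_1-\mu_j=j-1$ for $j<n$, and $\mu_1-\mu_n=n-1-\nu$. Hence
\[
\operatorname*{Res}_{S=d-\nu}H(S,\mu(\nu))=2nC_n\prod_{j=2}^{n-1}\Gamma\Big(\frac{j-1}2\Big)\cdot\frac{\Gamma(\frac{n-1-\nu}2)}{\Gamma(\frac{d-\nu}2)}.
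\]
Insert this in \eqref{epstein} and substitute $S=d-\nu$, so that $\xi=n-\nu$. We obtain the integral of $\wt W\Phi$, and this defines $\kappa_n$.
\end{proof}

\subsection{Unsmoothing}
Fix a smooth $\psi\ge0$ supported in $(0,1)$ with $\int\psi=1$, and put $\Psi(x)=\int\psi(y)e^{xy}dy$. For $T\ge2$ let $\delta=T^{-2n}$, and define the admissible functions
\[
W^\pm(x)=\int\psi(y)\,\mathbf 1_{x\le Te^{\pm\delta y}}\,dy.
\]
Then $W^-\le\mathbf 1_{[0,T]}\le W^+$ and $\wt W^\pm(S)=T^S\Psi(\pm\delta S)/S$. On a fixed vertical line we have $\Psi(\pm\delta S)\ll(1+\delta|S|)^{-1}$. So for $0<\e<1$,
\begin{equation}\label{mellinbound}
\wt W^\pm(S)\ll T^{\Re S+2n\e}|S|^{-1-\e}.
\end{equation}
Also $\Psi(\pm\delta S)=1+O((\delta|S|)^{1/4})$, and $\Psi(\pm\delta d)=1+O(\delta)$.

Let $\mathcal I(T)$ be the second term on the right of \eqref{formula}. It converges absolutely by Lemma \ref{Philemma}. Replacing $\Psi$ by $1$ in the two main terms of $\Delta(W^\pm)$ costs $O(\delta T^d+\delta^{1/4}T^{d-n/2})$, by the same lemma. Therefore, for every pair $z,w$,
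\begin{equation}\label{sandwich}
|E_n(T;z,w)-\mathcal I(T)|\le\max_\pm|\Delta(W^\pm)|+O(T^{d-n}).
\end{equation}

\subsection{Proof of Theorems \ref{main} and \ref{explicit}}
Fix a small $\e>0$ and take $\sigma=b+\e$. Since $X$ has finite volume, Proposition \ref{lindelof} and the Cauchy--Schwarz inequality give
\[
\int_X\int_\R|R(S;z,w)|\,|S|^{-1-\e}\,dt\,dz<\infty.
\]
So the inner integral is finite for almost every $z$. For such $z$, Proposition \ref{smooth} and \eqref{mellinbound} give, for all $T\ge2$,
\[
\Delta(W^\pm)\ll T^{d/2+nb+3n\e}.
\]
Let $B_w$ be the set of $z$ for which the inner integral is finite for every small $\e$ of the form $1/j$. Then \eqref{sandwich} proves Theorem \ref{explicit} for $z\in B_w$.

By Lemma \ref{Philemma} we may move the contour of $\mathcal I(T)$ to $\Re\xi=\Theta+\e$. Thus, for every pair $z,w$,
\begin{equation}\label{Ibound}
\mathcal I(T)\ll T^{d-n+\Theta+\e}.
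\end{equation}
This proves Theorem \ref{main}. For fixed $z$, use the second assertion of Proposition \ref{lindelof}.\qed

\section{Lower bounds for the error term}

\subsection{Poles force oscillation}
For $n\ge4$ put $F=\Phi$. For $n=3$ put $F=\Phi+R_c$, where
\[
R_c(S)=\sum_uH(S,\mu_u)u(z)\overline{u(w)}
\]
and $u$ runs over an orthonormal basis of Maass cusp forms. By \eqref{unitary}, a non-tempered cusp form has parameter $(\beta+iy,-\beta+iy,-2iy)$ with $0<\beta\le\vartheta$. It produces exactly one pole of $H$ in $\Re S>3$, a simple one at $S=3+3(\beta+iy)$. Tempered forms produce none. Only finitely many non-tempered forms have $y$ in a given bounded set. So by \eqref{pointwise}, $R_c$ is meromorphic in $\Re S>3$.

In all cases $F$ is meromorphic in $0<\Re\xi\le4/3$. Its poles there have $\Re\xi\le15/14$, and it has polynomial growth in $5/4\le\Re\xi\le4/3$.

\begin{lemma}\label{pole}
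If $F$ has a pole at $S_0$ with $d-n<\Re S_0<d-n+5/4$, then $E_n(T;z,w)=\Omega(T^{\Re S_0})$.
\end{lemma}

\begin{proof}
Put $a=\Re S_0$ and suppose that $E_n=o(T^a)$. Choose $W\in C_c^\infty(0,\infty)$ with $\wt W(S_0)\ne0$. Let
\[
J(T)=\frac1{2\pi i}\int\wt W(S)F(S)T^S\,dS,
\]
taken over any vertical line with $5/4\le\Re\xi\le4/3$. Partial summation and Proposition \ref{smooth}, applied to $W(x/T)$, give
\[
-\int_0^\infty E_n(Tx;z,w)W'(x)\,dx=J(T)+O(T^{d-n+\e})\qquad(T\ge1).
\]
Here we take $\sigma$ close to $b$ if $n\ge4$. If $n=3$, we take $\sigma=5/12$ and move the non-cuspidal part of $R$ to a line with small $\sigma>0$. By Proposition \ref{gap}, this crosses no pole.

Thus $J(T)=o(T^a)$ as $T\to\infty$. Also $J(T)\ll T^{d-n+4/3}$ for all $T>0$. So $\int_0^\infty J(T)T^{-S}dT/T$ is holomorphic for $a<\Re S<d-n+4/3$, and at $S=S_0+x$ it is $o(1/x)$ as $x\to0^+$. By Mellin inversion and analytic continuation it equals $\wt W(S)F(S)$. This contradicts the pole at $S_0$.
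\end{proof}

\subsection{Every pair}
We must show that the numerator of $\Phi$ cannot cancel all the zeros of $\zeta$. We use the Bohr--Landau method.

\begin{lemma}\label{zeros}
For $g\in G$, the function $Z(g,\nu)$ has $O_g(T)$ zeros with $\Re\nu\ge n-1/2$ and $|\Im\nu|\le T$, counted with multiplicity.
\end{lemma}

\begin{proof}
Let $c$ be the volume of the unit ball in $\R^n$, and put
\[
D(x)=\#\{v\in\Z^n\setminus\{0\}:|vg|\le e^x\}-ce^{nx}\mathbf 1_{x\ge0}.
\]
This vanishes for large negative $x$. Landau's bound $D(x)\ll e^{xn(n-1)/(n+1)}$ \cite{La} gives $D(x)\ll e^{(n-3/2)x}$. Therefore
\[
\widehat D(\nu):=\int_\R D(x)e^{-\nu x}dx=\frac{Z(g,\nu)}\nu-\frac c{\nu-n}\qquad(\Re\nu>n-\tfrac32).
\]
Let $h=1/T$ and $D_h(x)=D(x+h)-D(x)$. Since $D$ is a difference of increasing functions of size $O(e^{nx})$, we have $\int_j^{j+1}|D_h|\ll he^{nj}$. With $\alpha=n-2/3$, it follows that
\[
\int_\R|D_h(x)|^2e^{-2\alpha x}dx\ll h\sum_{j\ge0}e^{(2n-3/2-2\alpha)j}\ll h.
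\]
The transform of $D_h$ is $(e^{h\nu}-1)\widehat D(\nu)$. For $\nu=\alpha+iy$ with $|y|\le T$ and $T$ large, we have $|e^{h\nu}-1|\gg h|\nu|$. Plancherel's theorem now gives
\[
\int_{-T}^T|Z(g,\alpha+iy)|^2dy\ll T.
\]
By concavity, $\int_{-T}^T\log|Z(g,\alpha+iy)|\,dy\le O(T)$. Let $r$ be the length of a shortest nonzero vector of $\Z^ng$. Then $r^\nu Z(g,\nu)$ has polynomial growth, and tends uniformly to a positive integer as $\Re\nu\to\infty$. Littlewood's lemma, applied as in \cite[\S\S9.9, 9.15]{Ti}, bounds the sum of $\Re\nu-\alpha$ over the zeros with $\Re\nu>\alpha$ and $|\Im\nu|\le T$ by $O(T)$. Since $\alpha<n-1/2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{omega}(a)]
By \eqref{fe} and Lemma \ref{zeros}, the product $Z(z,n-\xi)Z(w,\xi)$ has $O(T)$ zeros on $\Re\xi=1/2$ up to height $T$. By Selberg's theorem \cite[Ch.~X]{Ti}, $\zeta$ has $\gg T\log T$ zeros there. The other factors of $\Phi$ are finite and nonzero on this line. So $\Phi$ has a pole with $\Re\xi=1/2$, and Lemma \ref{pole} applies.
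\end{proof}

\subsection{Almost every pair}
\begin{proof}[Proof of Theorem \ref{omega}(b)]
Let $\varrho$ be a nontrivial zero of $\zeta$. We first check that $Z(\cdot,n-\varrho)$ and $Z(\cdot,\varrho)$ do not vanish identically. For $y>0$ and $x\in[0,1]^{n-1}$, define $g_{x,y}\in G$ by
\[
(v',v_n)g_{x,y}=\big(y^{-1/(n-1)}v',\ y(v_n+v'\cdot x)\big).
\]
Separate the terms with $v'=0$ and unfold the others. For $\Re\nu>n$, and by continuation for all non-real $\nu$, this gives
\[
\int Z(g_{x,y},\nu)\,dx=2\zeta(\nu)y^{-\nu}+c(\nu)y^{(\nu-n)/(n-1)},
\]
with $c(\nu)$ independent of $y$. At $\nu=n-\varrho$ the two exponents differ and $\zeta(\nu)\ne0$. Hence $Z(\cdot,n-\varrho)\not\equiv0$, and then $Z(\cdot,\varrho)\not\equiv0$ by \eqref{fe}.

Let $S_0=d-n+\varrho$, and let $k$ be the multiplicity of $\varrho$. The coefficient of $(S-S_0)^{-k}$ in $F$ is a nonzero constant times $Z(z,n-\varrho)Z(w,\varrho)$. If $n=3$, there may be an additional finite sum of terms $u(z)\overline{u(w)}$ from $R_c$. These cannot cancel it identically. Indeed, the parameter $\mu(3-\varrho)$ has two coordinates that differ by $1$, which is impossible for a cusp form because $2\vartheta<1$.

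Next let $n=3$, and let $S_0=3+3(\beta+iy)$ come from a non-tempered cusp form, with $S_0-3$ not a zero of $\zeta$. The residue of $F$ at $S_0$ is a nonzero constant times $\sum u(z)\overline{u(w)}$, summed over the forms with that parameter. This does not vanish identically either.

In both cases the coefficient is real analytic on the connected manifold $G\times G$, so it is nonzero almost everywhere. There are countably many points $S_0$, and the supremum of their real parts is $d-n+\Theta_n$. Lemma \ref{pole} completes the proof.
\end{proof}

Corollary \ref{exact} follows from Theorems \ref{main} and \ref{omega}(b) and Fubini's theorem.

\section{The diagonal and other submanifolds}

We now prove Theorem \ref{manifold}. Since $\dim\mathcal M\le n^2+n-2$, we have $n\ge15$ in both cases.

\subsection{Separating the frequencies}
Let $Q\ge2$ be a power of $2$ and let $Q\le T\le2Q$. Fix $\phi_0\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/2,4]$, and put $\phi(x)=\phi_0(x)/x$. Define the admissible functions
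\[
W_Q(x)=(1-\phi_0(x/Q))\mathbf 1_{x\le Q},\qquad W_{Q,y}(x)=\phi(x/Q)(x/Q)^{-iy}.
\]
Mellin inversion gives
\[
W^\pm=W_Q+\frac1{2\pi}\int_\R\wt W^\pm(1+iy)Q^{-1-iy}\,W_{Q,y}\,dy.
\]
As $W_Q$ is a dilate of a fixed function, Proposition \ref{smooth} gives $\Delta(W_Q)\ll Q^{d-n+\e}$. By \eqref{mellinbound},
\begin{equation}\label{split}
\Delta(W^\pm)\ll Q^{d-n+\e}+Q^{2n\e}\int_\R\frac{|\Delta(W_{Q,y})|}{(1+|y|)^{1+\e}}\,dy.
\end{equation}

\begin{lemma}\label{low}
For $n\ge15$, every pair $z,w$ and $|y|\le Q$, we have $\Delta(W_{Q,y})\ll Q^{d-n+\e}$.
\end{lemma}

\begin{proof}
For $\omega\in\Pi^*$ put $\ell=\max\{1,\lceil2\beta(\mu_\omega)\rceil\}$. For the constant function and the Epstein family put $\ell=n-3$. By Proposition \ref{gap} and \eqref{munu}, in all cases $\ell\le n-3$ and $\omega\in\Pi_\ell$.

In Proposition \ref{smooth}, move the line for each $\omega$ to $\sigma=\ell/2+\e$. No pole is crossed. We have $\wt W_{Q,y}(S)=Q^S\wt\phi(S-iy)$. So by \eqref{pointwise}, the $\omega$ with a given $\ell$ contribute
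\[
\ll Q^{d/2+n\ell/2+n\e+\max\{e_\ell,0\}}.
\]
Now $n\ell/2\le d/2-n$. Moreover
\[
\frac{n\ell}2+e_\ell\le\frac{n^2+n+2}4+\frac{n^2}8\le\frac d2-n,
\]
where the last inequality is equivalent to $n^2-14n-4\ge0$.
\end{proof}

For $|y|>Q$, the two main terms in $\Delta(W_{Q,y})$ are $O(Q^{d-n})$, by Lemma \ref{Philemma} and the decay of $\wt\phi$. It remains to bound
\[
\Sigma_{Q,y}=\sum_{\gamma\in\Gamma}W_{Q,y}(\|z^{-1}\gamma w\|).
\]

\subsection{A volume estimate}
Use local coordinates $x$ on $\mathcal M$, with smooth lifts $z(x),w(x)\in G$. On the diagonal take $z(x)=w(x)$. For a nonzero real matrix $M$ put
\[
L_M(x)=\log\|z(x)^{-1}Mw(x)\|.
\]
On compact sets, all $x$-derivatives of $L_M$ of positive order are bounded uniformly in $M$.

A tangent vector at $(z,w)$ is represented by a curve $r\mapsto(ze^{rP},we^{rP'})$, with $P,P'$ symmetric and traceless. Write $g=z^{-1}Mw$. The derivative of $L_M$ along this vector is $q_{P,P'}(g)/\|g\|^2$, where
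\[
q_{P,P'}(g)=\tr(g^TgP')-\tr(gg^TP).
\]
If $p_i$ and $p_j'$ are the eigenvalues of $P$ and $P'$, this quadratic form has the $n^2$ eigenvalues $p_j'-p_i$.

\begin{lemma}\label{volume}
Every point of $\mathcal M$ has a neighbourhood $U$ such that, uniformly for $x\in U$, all vectors $c$ and $0<\eta<1$,
\[
\vol\{M\in\R^{n\times n}:\|M\|\asymp1,\ |\nabla L_M(x)-c|\le\eta\}\ll\eta^{6n}.
\]
\end{lemma}

\begin{proof}
We may assume that $c$ is bounded, and we use $g$ as the variable.

\emph{The diagonal.} Here $P=P'$ is arbitrary, so the condition fixes $(g^Tg-gg^T)/\|g\|^2$ up to $O(\eta)$. Cut the range of $\|g\|^2$ into $O(1/\eta)$ intervals of length $\eta$. On each of them $g^Tg-gg^T$ is fixed up to $O(\eta)$. Write $g=g_1+g_2$ with $g_1$ symmetric and $g_2$ antisymmetric. Then
\[
g^Tg-gg^T=2(g_1g_2-g_2g_1).
\]
If $g_1$ has eigenvalues $\lambda_i$, then diagonalizing it shows that $g_2$ lies in a set of volume $\ll\eta^{d/2}\prod_{i<j}|\lambda_i-\lambda_j|^{-1}$. This product cancels the Jacobian in Weyl's integration formula for $g_1$. The total volume is therefore $\ll\eta^{d/2-1}$, and $d/2-1\ge6n$ for $n\ge15$.

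\emph{Dimension at least $30n$.} Let $\mathcal C$ be the set of $(P,P')$ for which both matrices have an eigenvalue of multiplicity at least $n-12$. Each of them is then the traceless part of a symmetric matrix of rank at most $12$. So $\mathcal C$ is a closed semialgebraic cone of dimension at most $24n$. A generic $6n$-dimensional subspace of the tangent space therefore meets $\mathcal C$ only in $0$. Choose the first $6n$ coordinate directions to span such a subspace at the given point. The same property then holds at all nearby points.

Let $q_1,\dots,q_{6n}$ be the forms attached to these directions, and put $\mathbf q(g)=(q_i(g)-c_i\|g\|^2)_{i\le6n}$. Our condition implies $|\mathbf q(g)|\ll\eta$. For $\lambda\ne0$, the form $\lambda\cdot\mathbf q$ has eigenvalues $p'_j-p_i-\lambda\cdot c$, for some $(P,P')\notin\mathcal C$. At least $13n$ of these are nonzero, because one of $P,P'$ has all its multiplicities at most $n-13$. By compactness, at least $13n$ of them are $\gg|\lambda|$ in absolute value, uniformly in $x\in U$ and $c$. By Fourier inversion, the volume is
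\begin{align*}
\ll\int e^{-\pi\|g\|^2-\pi|\mathbf q(g)|^2/\eta^2}dg
&\le\eta^{6n}\int_{\R^{6n}}\Big|\int e^{-\pi\|g\|^2+2\pi i\lambda\cdot\mathbf q(g)}dg\Big|\,d\lambda\\
&\ll\eta^{6n}\int_{\R^{6n}}(1+|\lambda|)^{-13n/2}d\lambda\ll\eta^{6n}.\qedhere
\end{align*}
\end{proof}

\subsection{The high frequencies}

\begin{lemma}\label{high}
After shrinking $U$, we have $\int_U|\Sigma_{Q,y}|^2dx\ll Q^{2(d-n)+\e}$ uniformly for $|y|\ge Q$.
\end{lemma}

\begin{proof}
Let $m=\dim\mathcal M$ and $\eta=Q^{-1/2+\e}$. Majorize the indicator of $U$ by a sum of $O(\eta^{-m})$ bumps $\chi((x-x_0)/\eta)$, where $\chi\ge0$ is fixed and smooth with compact support. Expand the square. Only the $O(Q^d)$ matrices with $\|\gamma\|\asymp Q$ occur. A pair $\gamma,\gamma'$ gives an integral with phase $y(L_\gamma-L_{\gamma'})$. Its amplitude is the bump times a function with bounded derivatives.

Suppose that $|\nabla L_\gamma(x_0)-\nabla L_{\gamma'}(x_0)|\ge C\eta$, for a large constant $C$. Substitute $x=x_0+\eta x'$. The phase becomes $y\eta^2$ times a function of $x'$ whose gradient is $\gg1$ and whose higher derivatives are $O(1)$. Since $|y|\eta^2\ge Q^{2\e}$, repeated integration by parts shows that these pairs contribute $O(1)$ in total.

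Every other pair contributes $O(\eta^m)$ for each bump. The matrices $\gamma'/Q$ are $1/Q$-separated, and $1/Q\le\eta$. The gradient $\nabla L_M(x_0)$ is invariant under scaling of $M$, and is Lipschitz in $M$ on $\|M\|\asymp1$. So by Lemma \ref{volume}, each $\gamma$ has $O(Q^{n^2}\eta^{6n})$ partners $\gamma'$. Since $n^2=d+n$, the total is
\[
\ll Q^{d+n^2}\eta^{6n}=Q^{2(d-n)+6n\e}.\qedhere
\]
\end{proof}

\subsection{Completion of the proof of Theorem \ref{manifold}}
By Lemma \ref{high} and the Cauchy--Schwarz inequality, the function
\[
\sum_{Q=2,4,8,\dots}Q^{-(d-n+\e)}\int_{|y|>Q}|\Sigma_{Q,y}|\,|y|^{-1-\e}\,dy
\]
is integrable over $U$. It is therefore finite almost everywhere. At such a point, \eqref{split} and Lemma \ref{low} give
\[
\Delta(W^\pm)\ll T^{d-n+(2n+1)\e}\qquad(T\ge2).
\]
Take $\e=1/j$ and cover $\mathcal M$ by countably many sets $U$. Then \eqref{sandwich} gives \eqref{formula}, and \eqref{Ibound} gives the bound of Theorem \ref{main}, almost everywhere on $\mathcal M$.

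Finally, for each $\varrho$, the function $Z(z,n-\varrho)Z(z,\varrho)$ is a product of two real analytic functions of $z$, neither identically zero. So it is nonzero almost everywhere, and Lemma \ref{pole} gives \eqref{limsup} on the diagonal.\qed

\end{document}
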